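\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\ld}{\mathsf a}
\newcommand{\NE}{\overline{NE}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}

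\begin{document}

\title[Cone and contraction theorems in mixed characteristic]{The cone and contraction theorems for log canonical pairs in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the basepoint free theorem, the discreteness of negative extremal rays and the existence of their contractions for log canonical pairs of any dimension over a field or a Dedekind domain of mixed characteristic. All residue characteristics are allowed, and resolution of singularities is not assumed.
\end{abstract}

\maketitle

\section{Introduction}

In characteristic zero, the cone and contraction theorems for log canonical pairs are consequences of vanishing theorems \cite{Amb,Fuj}. In positive characteristic they were obtained for threefolds, with restrictions on the characteristic, in work beginning with \cite{Keel} and continuing through \cite{HX,CTX,Bir,BW,HNT,DW}. For threefolds in mixed characteristic see \cite{BMP,TY}. In arbitrary dimension, Cascini, Tanaka and Xu \cite{CTX} proved a rationality theorem for strongly $F$-regular pairs.

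In dimension four, Waldron \cite{Wal} proved the cone theorem for $\Q$-factorial log canonical pairs with $K_X+\Delta$ numerically equivalent to an effective divisor. His proof builds on \cite{HW}, excludes residue characteristics $2$, $3$ and $5$, and assumes log resolutions. It also contracts those extremal rays of a dlt pair which are negative on a component of $\lfloor\Delta\rfloor$. We obtain the cone decomposition without these hypotheses on the pair, and we contract every negative extremal ray.

Throughout, $R$ is a field, or an excellent Dedekind domain whose maximal ideals have positive residue characteristic, and $U$ is quasi-projective over $R$.

\begin{theorem}\label{thm:cone}
Let $(X,\Delta)$ be a log canonical pair of any dimension, projective over $U$, with $\Delta$ a $\Q$-boundary. Then the $(K_X+\Delta)$-negative extremal rays $R_i$ of $\NE(X/U)$ are countable in number, each is spanned by a curve, and the following hold.
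\begin{enumerate}
\item $\NE(X/U)=\NE(X/U)_{K_X+\Delta\ge0}+\sum_iR_i$.
\item If $A$ is a $U$-ample $\Q$-divisor, then $K_X+\Delta+A$ is negative on only finitely many $R_i$. In particular the $R_i$ are discrete in the half-space $K_X+\Delta<0$.
\item For each $i$ there is a contraction $f\colon X\to Z$ onto a normal scheme projective over $U$, which contracts exactly the curves with class in $R_i$.
\item If $D$ is Cartier and $D\cdot R_i=0$, then a positive multiple of $D$ is linearly equivalent to the pullback of a Cartier divisor on $Z$.
\end{enumerate}
\end{theorem}

The contractions come from the basepoint free theorem.

\begin{theorem}\label{thm:bpf}
Let $(X,\Delta)$ be as in Theorem~\ref{thm:cone}. If $L$ is a $U$-nef Cartier divisor and $L-(K_X+\Delta)$ is $U$-ample, then $L$ is semiample over $U$.
\end{theorem}

We record two consequences. Over our bases, the second removes the effectivity hypothesis from the remaining assertion of \cite[Theorem 1.1]{Wal}.

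\begin{corollary}\label{cor:rat}
If $K_X+\Delta$ is not nef over $U$ and $H$ is a $U$-ample Cartier divisor, then the largest $t$ for which $H+t(K_X+\Delta)$ is $U$-nef is rational.
\end{corollary}

\begin{corollary}\label{cor:length}
If the contraction of $R_i$ is not birational, then $R_i$ is spanned by a rational curve $\Gamma$ in a geometric fibre with $-(K_X+\Delta)\cdot\Gamma\le\dim X+1$.

Suppose that $X$ is a $\Q$-factorial fourfold satisfying the log resolution conjecture of \cite{Wal}, and that $R$ has no residue characteristic $2$, $3$ or $5$. Then every $R_i$ is spanned by such a curve with $-(K_X+\Delta)\cdot\Gamma\le6$.
\end{corollary}

\subsection{Outline of the proof}
We do not use adjunction or induction on log canonical centres. The main step is Theorem~\ref{thm:sep}. For $L$ as in Theorem~\ref{thm:bpf}, it says that two points joined by a chain of $L$-trivial curves are joined by such a chain of bounded degree. It also bounds Seshadri constants of $L$ from below. Applied to $X$ and to a $\mathbb P^1$-bundle over $X$, it gives a closed equivalence relation on each fibre, along which $L$ descends. Semiampleness then follows from theorems of Keel and Witaszek.

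To prove the bound, we combine the orders of vanishing at the two points into one filtration. This is the geodesic construction of K-stability, and we control it by a summation formula, as in \cite{XZ}; the formula goes back to \cite{Mus}. In place of multiplier ideals we use forms which lift to all alterations, following \cite{BMP,TY,HLS}. If the points are too far apart, the filtration yields a real valuation whose log discrepancy, measured with these forms, is negative.

Without resolution it is not clear that this contradicts log canonicity, which concerns only divisorial valuations. Theorem~\ref{thm:ld} shows that it does. Its proof adapts the approximation of valuation ideals in \cite{ELS} to a suitably chosen regular alteration.

\begin{remark}
Outside the cases in Corollary~\ref{cor:length}, we do not prove that the $R_i$ contain rational curves, or bound their lengths in terms of the dimension. We do not treat flips. Our base ring is less general than that of \cite{Wal}, because we use regular alterations and the theorems of \cite{Fuj} in characteristic zero.
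\end{remark}

\section{Preliminaries}

A pair $(X,\Delta)$ has $X$ normal and integral, $\Delta\ge0$ and $K_X+\Delta$ $\Q$-Cartier. We write $\ld(v)$ for the log discrepancy of a divisorial valuation $v$, with $\ld(tv)=t\,\ld(v)$. The pair is log canonical if $\ld(\ord_E)\ge0$ for all prime divisors $E$ on normal birational models. This is preserved by smooth pullback \cite[2.14--2.15]{Kol}. Positivity is always relative to the base. Alterations are normal and projective.

\subsection{Curves and ample divisors}
A curve in a geometric fibre of $X\to U$ has an integral class in $\NE(X/U)$, and specializes to an effective cycle over a closed point. Only finitely many such classes have degree below a given bound with respect to a given ample divisor.

\begin{lemma}\label{lem:quadrics}
Let $\pi\colon X\to U$ be projective. There is an ample Cartier divisor $H$ such that, for every nef Cartier divisor $P$, the divisor $M=H+P$ is very ample and each geometric fibre of $X\subset\mathbb P(\pi_*\cO_X(M))$ is set-theoretically an intersection of quadrics.
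\end{lemma}

\begin{proof}
Embed $X$ in $\mathbb P^a_U$, with coordinates $z_i$. By Fujita vanishing \cite[Theorem 1.5]{Keeler}, we can choose $H$ so that $\mathcal M=\cO_X(M)(-1)$ is $0$-regular for all $P$. Over an affine open subset of $U$, the map $\bigoplus_i z_iH^0(\mathcal M)\to H^0(M)$ is then onto, and its kernel gives a presentation of the sheaf $\mathcal M$ by linear relations.

Let $\ell$ be a geometric point of $\mathbb P(H^0(M))$ at which all quadrics $(z_is)(z_jt)-(z_js)(z_it)$ vanish. Then $\ell(z_is)=\alpha_i\ell'(s)$ for a point $\alpha\in\mathbb P^a$ and a functional $\ell'\neq0$. Since $\ell'$ kills the relations evaluated at $\alpha$, it factors through the fibre of $\mathcal M$ at $\alpha$. Thus $\alpha\in X$, and $\ell$ is its image.
\end{proof}

\subsection{Inputs}

\subsubsection{Vanishing}
For an integral scheme $Y$, let $\cO_Y^+$ be the integral closure of $\cO_Y$ in an algebraic closure of its function field. Over a local ring $(\Lambda,\fm)$, put $H^i_\fm(Y,-)=H^iR\Gamma_\fm R\Gamma(Y,-)$.

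\begin{theorem}[{\cite{Bhatt}, \cite[Section 3]{BMP}}]\label{thm:bhatt}
Let $\Lambda$ be a complete Noetherian local ring of positive residue characteristic, and let $Y$ be normal, integral and projective over $\Lambda$, of dimension $n$. Let $\cP$ be a line bundle on $Y$.
\begin{enumerate}
\item If $\cP$ is big and semiample, then $H^i_\fm(Y,\cO_Y^+\otimes\cP^{-1})=0$ for $i<n$.
\item At a closed point $y$ we have $H^i_y(\cO_Y^+)=0$ for $i<n$.
\item The groups $H^i_\fm(Y,\cO_Y^+\otimes\cP^{-1})$ do not change when $Y$ is replaced by an alteration.
\end{enumerate}
\end{theorem}

\subsubsection{Semiampleness}

\begin{theorem}\label{thm:inputs}
Let $L$ be a nef line bundle on a projective $U$-scheme $X$.
\begin{enumerate}
\item \cite[Theorem 0.2]{Keel} Suppose $U$ is the spectrum of a field of characteristic $p>0$. If $L$ is semiample on a closed subset containing all positive-dimensional subvarieties on which it is not big, then $L$ is semiample.
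\item \cite[Theorem 4.1]{BS} In the same situation, let $Y\to X$ be proper and surjective. If a section of $L|_Y$ is constant on every geometric fibre, then its $p^e$-th power descends to $X$ for $e\gg0$.
\item \cite[Theorem 1.2]{Wit} If $L$ is semiample on $X_\Q$ over $U_\Q$, and on $X_u$ for every $u\in U$ of positive characteristic, then $L$ is semiample.
\end{enumerate}
\end{theorem}

\subsection{The local setting}

\begin{setting}\label{set}
The ring $(\Lambda,\fm)$ is the completion of a local ring $\Lambda_0$ which is essentially of finite type over $R$ and has positive residue characteristic. The pair $(X,\Delta)$ is a connected component of the base change of a log canonical pair projective over $\Lambda_0$, and $n=\dim X\ge2$. We write $K$ for the function field of $X$ and $K^+$ for its algebraic closure. Valuations are real valued and nonnegative on $\Lambda$.
\end{setting}

A Rees valuation of a nonzero ideal $\fb\subset\cO_X$ is a positive multiple of $\ord_E$, where $E$ is a component of the divisor defined by $\fb$ on its normalized blowup. Suppose that $\fb$ is cosupported in the closed fibre. Then it is defined over $\Lambda_0$. As $\Lambda_0\to\Lambda$ is regular, we obtain two facts.
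\begin{enumerate}
\item[(A)] Every Rees valuation $v$ of $\fb$ has $\ld(v)\ge0$.
\item[(B)] For each $j\geq1$ there is a regular alteration of $X$ on which $\fb$ becomes the $j$-th power of an invertible ideal.
\end{enumerate}
Here (B) uses the existence of regular alterations of schemes of finite type over $R$; see \cite{dJ} and \cite[Theorem 1.2.5]{Tem}.

\section{Log discrepancies of real valuations}

In this section we work in Setting~\ref{set}.

\subsection{Forms which lift to all alterations}
Let $\omega_K$ be the generic stalk of $\omega_X$. If $Y$ is an alteration with function field $K'\subset K^+$, the generic stalk of $\omega_Y$ is $\omega_{K'}=\Hom_K(K',\omega_K)$. The trace $\Tr\colon\omega_{K'}\to\omega_K$ is evaluation at $1$. The $K^+$-vector space
\[
\Omega=\Hom_K(K^+,\omega_K)=\varprojlim\omega_{K'}
\]
has projections $\tr_{K'}\colon\Omega\to\omega_{K'}$, and we put $\tr=\tr_K$. If $e_j$ is a basis of $K'/K$, with dual basis $e_j^*$, then
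\begin{equation}\label{eq:dual}
\tr_{K'}\phi=\sum_j\tr(e_j\phi)\,e_j^*.
\end{equation}

A \emph{system} is a finitely generated $\Lambda$-submodule $V\subset K^+$ such that $\cP=V\cO_Y$ is a big line bundle on some alteration $Y$. By duality,
\[
\Omega(V):=\Hom(\cO_Y^+,\omega_Y\otimes\cP)\subset\Omega
\]
is the Matlis dual of $H^n_\fm(Y,\cO^+_Y\otimes\cP^{-1})$. It is independent of $Y$ by Theorem~\ref{thm:bhatt}(3). Its traces are the spaces $\mathbf B^0$ of \cite{BMP}.

Write $V\le V'$ if $V\cO_Y\subset V'\cO_Y$ on some alteration. In that case $\Omega(V)\subset\Omega(V')$. Also $\Omega(fV)=f\Omega(V)$ for $0\ne f\in K^+$. We let $V^{1/j}$ denote a system generated by $j$-th roots of generators of $V$; the choices do not affect $\Omega(V^{1/j})$. If $M$ is a Cartier divisor on $X$ and $W\subset H^0(X,jM)$ is a system, then $\tr\Omega(W^{1/j})\subset H^0(X,K_X+M)$.

The next two lemmas are versions of Skoda's theorem and of the flatness argument behind subadditivity; compare \cite{MS,HLS,BMP2}.

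\begin{lemma}\label{lem:skoda}
For a system $V$ and $j\ge n$ we have $\Omega(V^j)=V^{j-n}\Omega(V^n)$.
\end{lemma}

\begin{proof}
Generators of $V$ give an exact Koszul complex
\[
0\to\cP^{-j-1}\to\textstyle\bigoplus\cP^{-j}\to\bigoplus\cP^{-j+1}\to\cdots.
\]
Tensor it with $\cO_Y^+$. By Theorem~\ref{thm:bhatt}(1), the first map is injective on $H^n_\fm$. Dually, $\Omega(V^{j+1})=V\Omega(V^j)$.
\end{proof}

If the centre of a valuation $u$ on $Y$ is a regular point, let $u^Y(\eta)$ be the order of $\eta\in\omega_{K(Y)}$ as a rational section of $\omega_Y$.

\begin{lemma}\label{lem:regular}
Let $Y$ be an alteration with function field $K'$, and let $V\subset K'$ be a system with $\cP=V\cO_Y$ an ample line bundle. Let $u$ be a valuation of $K^+$ whose centre on $Y$ specializes to a regular closed point $y$. For each $0\ne f\in K^+$ there is $\phi\in\Omega(V^n)$ with
\[
u^Y(\tr_{K'}(f\phi))\le u(f)+n\min_{g\in V}u(g).
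\]
\end{lemma}

\begin{proof}
Put $S=\cO_{Y,y}$. Multiplying by elements of $K'$, we may assume that $f\in S^+$ and $VS=S$. Trivialize $\omega_Y$ at $y$, and let $I\subset S$ be generated by the $\tr_{K'}(f\phi)$ with $\phi\in\Omega(V^n)$. By Lemma~\ref{lem:skoda}, $I$ contains the corresponding elements for all $\Omega(V^j)$ with $j\ge n$. It suffices to show that $f$ is integral over $I$.

Fix $N$. For suitable $a$, choose sections $s_1,\dots,s_n$ of $\fm_y^N\otimes\cP^a$ whose common zero scheme is zero-dimensional. Their Koszul complex on $\cO_Y^+$ resolves $\cO_Y^+/(s)$, by Theorem~\ref{thm:bhatt}(2). For $j>na$, Theorem~\ref{thm:bhatt}(1) shows that the connecting map
\[
S^+/(s)\longrightarrow H^n_\fm(Y,\cO_Y^+\otimes\cP^{-j})
\]
is injective. Dually, $\Omega(V^j)$ surjects onto $\Hom_S(S^+,S/(s))$.

Since $S$ is regular, Theorem~\ref{thm:bhatt}(2) also gives $\operatorname{Tor}_1^S(S/\fm_y,S^+)=0$. Hence $S^+/(s)$ is free over the Artinian ring $S/(s)$. All coordinates of $f$ in a basis lie in the image of $I$, so $f\in(I+\fm_y^N)S^+$. Thus $f$ is integral over $I+\fm_y^N$ for all $N$, and therefore over $I$ \cite[Corollary 6.8.5]{SH}.
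\end{proof}

\subsection{Comparison with divisorial valuations}
Let $w$ be a valuation of $K$. For $\eta\in\omega_K$, let $w(\eta)$ be the value of $w$ on the $\Q$-Cartier divisor $\dv\eta+\Delta$. Thus, for a prime divisor $E$ on a normal birational model $Y$,
\begin{equation}\label{eq:disc}
\ord_E^Y(\eta)=\ord_E(\eta)+\ld(\ord_E)-1.
\end{equation}
For $f\in K^+$, let $w(f)$ be the minimum of its values under the extensions of $w$. For a system $V$, put $w(V)=\min_{f\in V}w(f)$.

\begin{definition}
Set
\[
\ld^+(w)=\sup\{w(V)-w(\tr\phi)\mid V\text{ a system},\ \phi\in\Omega(V),\ \tr\phi\ne0\}.
\]
\end{definition}

This is an analogue of the log discrepancies of \cite{JM} in characteristic zero and of \cite{Can} in characteristic $p$. The set is nonempty by Lemma~\ref{lem:regular}, (B) and \eqref{eq:dual}.

In the supremum it suffices to take $V=W^{1/j}$, with $W\subset H^0(X,jM)$ and $M$ very ample. Indeed, a generator of $V$ with minimal polynomial $\sum_i c_iT^{d-i}$ over $K$ may be replaced by the elements $c_i^{1/i}$, $i\geq1$. This increases $V$ for the order $\le$, and preserves $w(V)$. If $w$ is centred in the closed fibre, we may further add $\fm^NH^0(jM)$ to $W$ for $N\gg0$. Then the base locus of $W$ lies in the closed fibre.

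\begin{lemma}\label{lem:rees}
Let $v$ be a Rees valuation of an ideal $\fb$ cosupported in the closed fibre, and let $\xi\in X$ be its centre.
\begin{enumerate}
\item For each rational $0<\delta<1$ there is $\eta\in\omega_{X,\xi}$ such that
\[
v(\eta)\le(n+1)v(\fb)-\ld(v)\quad\text{and}\quad w(\eta)\ge(n+1-\delta)w(\fb)-\ld^+(w)
\]
for every valuation $w$ with centre $\xi$.
\item We have $\ld^+(v)\le\ld(v)\le(n+1)v(\fb)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $v=\ord_E$, with $E$ on the normalized blowup $Y$. As $E$ lies in the closed fibre, it contains a regular closed point of $Y$. Choose a sufficiently ample divisor $D$ avoiding $\xi$, so that $V=H^0(\fb(D))$ generates $\fb(D)$ and $V\cO_Y$ is ample. Choose $f\in V$ with $v(f)=v(\fb)$.

Lemma~\ref{lem:regular} gives $\eta\in\tr\Omega(f^{1-\delta}V^n)$ with $v^Y(\eta)<(n+1)v(\fb)$. Both sides are integers, so \eqref{eq:disc} gives the first inequality in (1). The second is the definition of $\ld^+$. The form $\eta$ is regular at $\xi$, because $f^{1-\delta}V^n$ is integral over $\cO_{X,\xi}$.

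In particular $v(\eta)\ge0$, which gives the upper bound for $\ld(v)$. Finally, for any system $V'$ and $\phi\in\Omega(V')$ we have $v^Y(\tr\phi)\ge\lfloor v(V')\rfloor>v(V')-1$. Hence $\ld^+(v)\le\ld(v)$.
\end{proof}

\begin{theorem}\label{thm:ld}
Every valuation $w$ of $K$ centred in the closed fibre has $\ld^+(w)\ge0$.
\end{theorem}

\begin{proof}
Suppose that $\ld^+(w)<0$, so that $w$ is nontrivial. Fix $\epsilon>0$ with $8(n+1)\epsilon<-\ld^+(w)$. Let $\xi$ be the centre of $w$, let $B=\cO_{X,\xi}$, and let $\fb_\mu\subset\cO_X$ be the ideal defined by $w\ge\mu$. We will find a Rees valuation of some $\fb_\mu$ which contradicts (A).

\emph{Step 1: choice of an alteration.}
Choose $V_0$ and $\phi_0\in\Omega(V_0)$ with
\begin{equation}\label{eq:opt}
w(\tr\phi_0)<w(V_0)-\ld^+(w)+\epsilon,
\end{equation}
where $V_0=W^{1/j}$ and the base ideal of $W$ is cosupported in the closed fibre. Apply (B) to this ideal to obtain a regular alteration $Y$, with function field $K'$. Let $w_1,\dots,w_l$ be the extensions of $w$ to $K'$. Then $\eta_0=\tr_{K'}\phi_0$ satisfies $w_i^Y(\eta_0)\ge w(V_0)$ for all $i$. Put
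\[
a_i=\sup\{w(V)-w_i^Y(\tr_{K'}\phi)\mid V\text{ a system},\ \phi\in\Omega(V)\}.
\]
These numbers are finite, by \eqref{eq:dual} and the finiteness of $\ld^+(w)$. We claim that some $a_i$ is at most $\epsilon$.

Otherwise there are $\phi_i\in\Omega(V_i)$ such that $\eta_i=\tr_{K'}\phi_i$ has $w_i^Y(\eta_i)<w(V_i)-\epsilon$. By weak approximation, write $1=\sum_i\theta_i$ in $K'$, with $w_k(\theta_i)\gg0$ for $k\neq i$. The elements $u_i=\theta_i\eta_0/\eta_i$ satisfy $w(u_iV_i)>w(V_0)+\epsilon$. Since $\eta_0=\sum u_i\eta_i$, we have $\tr\phi_0=\sum\tr(u_i\phi_i)$. This contradicts \eqref{eq:opt}. So we may assume $a_1\le\epsilon$.

\emph{Step 2: an estimate near $w$.}
We give the set of valuations the topology of pointwise convergence. We claim that there are $0\ne c\in B$ and a neighbourhood $\mathcal U$ of $w$ such that
\begin{equation}\label{eq:approx}
v(\fb_{m+w(c)})\le w(c)+4\epsilon+(m+3\epsilon)\frac{v(f)}{w(f)}
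\end{equation}
for all $v\in\mathcal U$ with centre $\xi$, all positive $m\in w(K^*)$, and all nonzero nonunits $f\in B$.

Let $\cO'=\{h\in K'\mid w(h)\ge0\}$. For each $e\in K'$, the values $w(\tr(he\phi_0))$ are bounded below for $h\in\cO'$. The pairing $(h,e)\mapsto\tr(he\phi_0)$ is nondegenerate. Hence, relative to a fixed basis, the determinants of the bases of $K'/K$ contained in $\cO'$ have values bounded below. Choose such a basis $e_j$ within $\epsilon$ of the infimum, and attaining it if $w$ is discrete. Write $h=\sum h_je_j$ for $h\in K'$. Cramer's rule gives
\begin{equation}\label{eq:cramer}
w(h)\ge m+2\epsilon,\quad m\in w(K^*)\quad\Longrightarrow\quad w(h_j)\ge m\ \text{ for all }j.
\end{equation}
(Divide $h$ by an element of $K$ of value $m$ if $w$ is discrete, and of value in $[m+\epsilon,m+2\epsilon]$ otherwise.)

Let $V=H^0(Y,D)$, where $D$ is very ample and avoids the centres of the $w_i$. Then $w_i(V)=0$ for all $i$. Choose $\sigma\in\omega_{K'}$ with $w_1^Y(\sigma)=0$ and $w_i^Y(\sigma)\le-a_i$ for $i>1$. For $f\in B$, rational $t>0$ and $\phi\in\Omega(V^n)$, write
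\[
\tr_{K'}(f^t\phi)=h\sigma .
\]
By Step 1, $w(h)\ge t\,w(f)-\epsilon$. All these forms lie in the finite $B$-module $H^0(Y_B,K_Y+nD)$. So there is a single $0\neq c\in B$ with $ch_j\in B$ for all $f,t,\phi,j$. By \eqref{eq:cramer},
\begin{equation}\label{eq:member}
t\,w(f)\ge m+3\epsilon\quad\Longrightarrow\quad ch_j\in\fb_{m+w(c)}B.
\end{equation}

A valuation $v$ close to $w$ has an extension $v'$ close to $w_1$. To see this, note that the minimum of the values of an element of $K'$ under the extensions of $v$ is computed from its minimal polynomial, so is continuous in $v$. Given finitely many $z\in K'^*$, choose $\theta$ with $w_1(\theta)=0$ and $w_i(\theta)\gg0$ for $i>1$, and let $v'$ minimize $v'(\theta)$. Then $v'(z^{\pm1})=v'(\theta z^{\pm1})-v'(\theta)\ge w_1(z^{\pm1})-o(1)$ as $v\to w$.

The value of a valuation on a Cartier divisor of $Y$ is a difference of minima of its values on finitely many functions. We can therefore choose $\mathcal U$ so that each $v\in\mathcal U$ has $v(c)\le w(c)+\epsilon$, and has an extension $v'$ with
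\[
n\,v'(V)\le\epsilon,\qquad v'^{\,Y}(\sigma)\ge-\epsilon,\qquad v'(e_j)\ge-\epsilon.
\]
By Lemma~\ref{lem:regular}, some $\phi$ gives $v'(h)\le t\,v(f)+2\epsilon$. Then $v(ch_j)\le w(c)+t\,v(f)+4\epsilon$ for some $j$. Letting $t$ decrease to $(m+3\epsilon)/w(f)$ and using \eqref{eq:member} proves \eqref{eq:approx}.

\emph{Step 3: the divisor.}
We may assume that $\mathcal U$ is defined by conditions on the values of nonunits $g_1,\dots,g_s\in B$. Let $g$ be their product, and let $\mu$ be a large multiple of $w(g)$, so that $w(\fb_\mu)=\mu$. Rees valuations compute the integral closures of the powers of $\fb_\mu B$. So one of them, normalized by $v(\fb_\mu)=\mu$, satisfies $v(g)\le w(g)$. Its centre is $\xi$.

For each $i$ we have $v(g_i)\ge\mu/\lceil\mu/w(g_i)\rceil$, and the right side tends to $w(g_i)$. Together with $v(g)\le w(g)$, this shows that $v\in\mathcal U$ for $\mu\gg0$. Now \eqref{eq:approx}, with $m=\mu-w(c)$, gives
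\[
v(f)\ge\frac{m-4\epsilon}{m+3\epsilon}\,w(f)\ge\Bigl(1-\frac{8\epsilon}\mu\Bigr)w(f)\qquad(f\in B).
\]
The same inequality holds for $\eta\in\omega_{X,\xi}$, since a multiple of $\dv\eta+\Delta$ is defined at $\xi$ by an element of $B$. Apply it to the forms of Lemma~\ref{lem:rees}(1), and let $\delta\to0$. We get
\[
\ld(v)\le(n+1)\mu-\Bigl(1-\frac{8\epsilon}\mu\Bigr)\bigl((n+1)\mu-\ld^+(w)\bigr)
=8(n+1)\epsilon+\Bigl(1-\frac{8\epsilon}\mu\Bigr)\ld^+(w).
\]
This is negative for $\mu\gg0$, contradicting (A).
\end{proof}

\section{Bounding chains of curves}

We remain in Setting~\ref{set} until Theorem~\ref{thm:sep}. For a section $s$ of a line bundle, $v(s)$ now denotes its order of vanishing. For a closed point $x$, let $\nu_x(s)$ be the minimum of $v(s)$ over the Rees valuations of $\fm_x$, normalized by $v(\fm_x)=1$. For an integral curve $\Gamma\ni x$ in the closed fibre, let $m_x(\Gamma)$ be the degree of the divisor defined by $\fm_x$ on its normalization. Degrees are taken over $\Lambda/\fm$.

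\begin{lemma}\label{lem:harnack}
Let $x\ne y$ be closed points of an integral curve $\Gamma$ in the closed fibre. There is $C>0$ such that every nonzero section $s$ of every line bundle $M$ satisfies
\[
\nu_y(s)\le C\nu_x(s)+\frac{M\cdot\Gamma}{m_y(\Gamma)}.
\]
\end{lemma}

\begin{proof}
Take a regular alteration on which the ideals of $\Gamma$, $x$ and $y$ become invertible, and an ample divisor $D$ on it. Let $F_x,F_y$ be the divisors of $\fm_x,\fm_y$. Choose a prime divisor $E$ with image $\Gamma$, and a component $E'$ of $F_x$ meeting $E$. Put $a=\ord_E(s)$ and $a'=\ord_{E'}(s)$.

Izumi's theorem \cite{Rees} gives $a'\le C_1\nu_x(s)$. The divisor $\dv s-aE-a'E'$ is effective and does not contain $E'$, and $M$ is trivial on $E'$. Intersecting with $E'\cdot D^{n-2}$ gives $a\le C_2a'$.

Likewise $\dv s-aE-\nu_y(s)F_y$ is effective and does not contain $E$. The class $\beta=E\cdot D^{n-2}$ has some degree $d>0$ over $\Gamma$, and $M\cdot\beta=d\,M\cdot\Gamma$ and $F_y\cdot\beta=d\,m_y(\Gamma)$. Intersecting with $\beta$ gives the result.
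\end{proof}

\begin{proposition}\label{prop:val}
There is a dense open subset $X^\circ\subset X$ with the following property. Let $x_1,x_2$ be closed points, and put $\nu_i=\nu_{x_i}$. Suppose that $C>0$ and a homomorphism $\gamma\colon\Pic X\to\R$ satisfy
\begin{equation}\label{eq:harnack}
\nu_2(s)\le C\nu_1(s)+\gamma(M)\qquad\text{for all $M$ and all }0\ne s\in H^0(M).
\end{equation}
Let $g$ be a nonzero section of an ample line bundle $G$, with $X_g=\{g\neq0\}\subset X^\circ$. Then there are a valuation $w$ of $K$ and a homomorphism $c\colon\Pic X\otimes\Q\to\R$ such that
\begin{enumerate}
\item $w(s)+c(M)\ge\nu_1(s)+\nu_2(s)$ for all $M$ and all $s\in H^0(M)$;
\item $c(G)\le(C+1)\nu_1(g)+\gamma(G)$;
\item $c(K_X+\Delta)\ge-2(n+1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:regular} on one regular alteration, and use \eqref{eq:dual}. The system $\sum_j e_jV^n$ which appears is $\le W_0:=H^0(X,M_0)$ for some effective very ample divisor $M_0$. So there is a dense regular open set $X^\circ$, disjoint from $\Delta$ and $M_0$, with this property: for every valuation $u$ of $K^+$ centred in $X^\circ$ and every $0\ne f\in K^+$,
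\begin{equation}\label{eq:test}
u(\tr(f\phi))\le u(f)\quad\text{for some }\phi\in\Omega(W_0).
\end{equation}

Put $J=2(n+1)$, and fix $r>0$ with $r(K_X+\Delta)$ Cartier. By a \emph{filtration} we mean a function $\chi$ from sections of line bundles to $[0,\infty]$, invariant under isomorphisms, with $\chi(0)=\infty$ and
\[
\chi(s+t)\ge\min(\chi(s),\chi(t)),\qquad\chi(st)\ge\chi(s)+\chi(t).
\]
Call $\chi$ \emph{admissible} if, for every Cartier divisor $M$, every system $W\subset H^0(jM)$ and every $\eta\in\tr\Omega(W^{1/j})$, the section $\eta^r$ of $r(K_X+\Delta+M)$ satisfies
\begin{equation}\label{eq:adm}
\tfrac1r\chi(\eta^r)\ge\tfrac1j\min_{s\in W}\chi(s)-J.
\end{equation}
The minimum can be computed on finitely many generators.

\emph{Step 1: an admissible filtration.}
Let $\chi_0(s)$ be the supremum of those $\lambda$ for which $s$ is a sum of sections $t$ with $\nu_1(t)+\nu_2(t)\ge\lambda$. This is a filtration, and $\chi_0\le(C+1)\nu_1+\gamma$ by \eqref{eq:harnack}.

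To check \eqref{eq:adm}, we may enlarge $W$ and assume that it is generated by sections $t_k$ with $\nu_1(t_k)+\nu_2(t_k)\ge\lambda$. Let $V$ be generated by roots $t_k^{1/jq}$, where $q\gg0$. By Lemma~\ref{lem:skoda}, $\eta$ is a sum of forms
\[
\eta_\tau\in\tr\Omega(\tau V^n)\subset H^0(K_X+M),\qquad\tau=\prod_k t_k^{b_k},\quad b_k\geq0,\quad\sum_kb_k=\frac{q-n}{jq}.
\]
Regard $\eta_\tau$ as a section of $K_X+\Delta+M$. Lemma~\ref{lem:rees}(2), applied to each Rees valuation of $\fm_{x_i}$, gives $\nu_i(\eta_\tau)\ge\sum_kb_k\nu_i(t_k)-(n+1)$. Hence
\[
\nu_1(\eta_\tau)+\nu_2(\eta_\tau)\ge(1-n/q)\lambda/j-J.
\]
Expanding $\eta^r$ and letting $q\to\infty$ proves that $\chi_0$ is admissible.

\emph{Step 2: making it multiplicative.}
We follow the proof of \cite[Theorem 1.2.1]{Ber}. The filtration $\chi_1(s)=\lim\chi_0(s^q)/q$ is homogeneous, meaning that $\chi_1(s^q)=q\chi_1(s)$. It is admissible, because replacing generators of $W$ by their $q$-th powers and $j$ by $qj$ does not change $\Omega(W^{1/j})$. It is still at most $(C+1)\nu_1+\gamma$.

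If $\chi$ is homogeneous and admissible, and $\chi(h)<\infty$, put
\[
\chi^h(s)=\lim_{q\to\infty}\bigl(\chi(sh^q)-q\chi(h)\bigr).
\]
The sequence is nondecreasing. The limit is a homogeneous filtration with $\chi^h\ge\chi$ and $\chi^h(sh)=\chi^h(s)+\chi(h)$. It is admissible, as one sees by applying \eqref{eq:adm} to $h^{qj}W$ and $h^q\eta$.

Consider the homogeneous admissible filtrations $\chi\ge\chi_1^g$ with $\chi(1)=0$ and $\chi(sg)=\chi(s)+\chi_1(g)$ for all $s$. This set is closed under suprema of chains and under $\chi\mapsto\chi^h$. By Zorn's lemma it has a maximal element $\chi$, which then satisfies $\chi(st)=\chi(s)+\chi(t)$ for all $s,t$.

\emph{Step 3: finiteness.}
The formula $w(s/g^a)=\chi(s)-a\chi(g)$ defines a semivaluation on $\cO(X_g)$. Its kernel is a point $z\in X_g$. A section $s$ has $\chi(s)=\infty$ exactly when it vanishes at $z$. This follows by multiplying $s$ into some $H^0(G^a)$ by a section not vanishing at $z$.

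Suppose that $z$ is not the generic point. Choose $0\neq f\in\cO(X_g)$ vanishing at $z$, say $f\in H^0(M_1)$ with $M_1=a\dv g$. Choose a $\mathbb Z$-valued valuation $u$ of $K$ with centre $z$, and an integer $j>u(f)$. All sections in $W=fW_0^j\subset H^0(j(M_0+M_1))$ vanish at $z$. By \eqref{eq:adm}, so do all $\eta\in\tr\Omega(W^{1/j})$. But \eqref{eq:test} gives such an $\eta$ with $u(\eta)\le u(f)/j<1$, a contradiction.

Thus $w$ is a valuation of $K$. It is centred in the closed fibre, since $\chi\ge\nu_1$. For $0\ne s\in H^0(M)$, the number $c(M)=\chi(s)-w(s)$ is independent of $s$, and $c$ extends to a homomorphism. Assertion (1) holds because $\chi\ge\chi_0$. Assertion (2) holds because $c(G)\le\chi(g)=\chi_1(g)$. Finally, \eqref{eq:adm} says that $\ld^+(w)\le J+c(K_X+\Delta)$. So (3) follows from Theorem~\ref{thm:ld}.
\end{proof}

We return to pairs over $U$.

\begin{theorem}\label{thm:sep}
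Let $(X,\Delta)$ be as in Theorem~\ref{thm:cone}, let $H$ be as in Lemma~\ref{lem:quadrics}, and let $N$ be a positive integer. There is an integer $b$ with the following property.

Let $M=H+P$, with $P$ a nef Cartier divisor. Let $G$ be a nef $\R$-Cartier divisor such that $G-M-N(K_X+\Delta)$ is ample. Let $x_1\ne x_2$ be closed points of a geometric fibre $F=X_{\bar u}$ of positive characteristic, which do not lie on a connected curve of $M$-degree at most $b$. Then
\begin{enumerate}
\item every connected curve $\Gamma\subset F$ through $x_1$ and $x_2$ has $G\cdot\Gamma>0$;
\item if $\Gamma$ is also integral, then $G\cdot\Gamma\ge\mult_{x_2}\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Embed $X$ in $\mathbb P^a_U$, with $a\geq1$. Let $\kappa$ bound the embedding dimensions of the local rings of $X\times\mathbb A^{2a}$. Put
\[
e=2N(\kappa+1)+1,\qquad l=\binom{\kappa+e}{\kappa},\qquad b=2^{l+1}.
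\]
Affine coordinates of $x_1$ and $x_2$ define a point of $\mathbb A^{2a}_U$. Base change to its complete local ring $\Lambda$, and take the connected component containing the image of $\Gamma$. We are now in Setting~\ref{set}, with $n\le\kappa$, and the $x_i$ are rational points of the closed fibre.

Applying Lemma~\ref{lem:harnack} along the image of $\Gamma$ gives an inequality \eqref{eq:harnack}, in which $\gamma$ is a nonnegative combination of the degrees on the components of $\Gamma$. If $\Gamma$ is integral, we get $\gamma(D)=D\cdot\Gamma/\mult_{x_2}\Gamma$; this ratio is unchanged by field extension because $x_2$ is rational. So both assertions follow if $\gamma(G)\ge1$. By continuity we may assume that $G$ is an ample $\Q$-divisor.

Let $Z_i$ be the base scheme of $W_i=H^0(\fm_{x_i}^e\otimes\cO(M))$. The module $H^0(M)/W_i$ has length at most $l$. By Lemma~\ref{lem:quadrics}, the geometric closed fibre of $Z_i$ is set-theoretically cut out by quadrics in a linear space of dimension less than $l$. By B\'ezout's theorem, the degrees of its irreducible components sum to at most $2^l$.

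Let $Z_i^0$ be the connected component of $Z_i$ containing $x_i$. Its closed fibre is geometrically connected, since $\Lambda$ is complete and $x_i$ is rational. Two points of an irreducible variety of degree $d$ lie on a connected curve of degree at most $d$, obtained by specializing a general linear section. Our hypothesis therefore forces $Z_1^0\cap Z_2^0=\emptyset$.

Let $\fb_i\subset\fm_{x_i}^e$ be the ideal of $Z_i^0$, and let $E_i$ be its divisor on its blowup. Then $M-E_i$ is nef. Indeed, $W_i$ generates it away from $Z_i\setminus Z_i^0$, and a curve over $Z_i\setminus Z_i^0$ is disjoint from $E_i$. Hence $M-tE_i$ is ample for $0<t<1$.

Fix a section $g_0$ of some Cartier multiple $jG$ with $g_0(x_1)\ne0$. Fix a nonzero section $d$ of an ample line bundle $D$ which vanishes on $X\setminus X^\circ$. Apply Proposition~\ref{prop:val} to $g=g_0^qd$, obtaining $w$ and $c$. By part (1) of that proposition, $c$ is nonnegative on ample divisors.

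The centre of $w$ lies outside $Z_i^0$ for some $i$. For rational $0<t<1$ and divisible $k$, there is a section of $\fb_i^{tk}\otimes\cO(kM)$ which does not vanish at this centre. Part (1) gives $c(kM)\ge tke$, so $c(M)\ge e$. Using part (3), we obtain
\[
c(G)\ge c(M)+Nc(K_X+\Delta)\ge e-2N(n+1)\ge1.
\]
Part (2) now gives
\[
qj\le c(qjG+D)\le(C+1)\nu_1(d)+qj\,\gamma(G)+\gamma(D).
\]
The outer terms do not involve $w$ or $c$. Letting $q\to\infty$ yields $\gamma(G)\ge1$.
\end{proof}

\section{Semiampleness on fibres}

Let $(X,\Delta)$ and $L$ be as in Theorem~\ref{thm:bpf}, and let $F$ be a geometric fibre of characteristic $p>0$. In this section points are closed points. For $x,y\in F$, write $x\sim y$ if $x=y$ or if both lie on a connected $L$-trivial curve. Let $\cR\subset F\times F$ be this equivalence relation.

\begin{lemma}\label{lem:closed}
\leavevmode
\begin{enumerate}
\item The relation $\cR$ is closed.
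\item If $V\subset F$ is a positive-dimensional subvariety on which $L$ is not big, then every point of $V$ lies on an $L$-trivial curve in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $N$ with $N(L-K_X-\Delta)-H$ ample, and take $b$ from Theorem~\ref{thm:sep}. Put $M=H+bL$ and $G=(b+N)L$. Curves of $M$-degree at most $b$ are $L$-trivial. So, by Theorem~\ref{thm:sep}(1), distinct points are equivalent exactly when they lie on a connected curve of $M$-degree at most $b$. Properness of the Chow variety gives (1).

In (2), the Seshadri constant of $G|_V$ at any point $x$ is zero. So there is an integral curve $\Gamma\subset V$ through $x$ with $G\cdot\Gamma<\mult_x\Gamma$. By Theorem~\ref{thm:sep}(2), every other point of $\Gamma$ is joined to $x$ by a connected curve of $M$-degree at most $b$. Hence the geometric generic point of $\Gamma$ is joined to $x$ by a chain of $L$-trivial curves.

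We conclude as in \cite{BCE}. Spread the chain out over a smooth projective curve $T$ covering $\Gamma$. We obtain smooth projective surfaces $S_1,\dots,S_k$ mapping to $F$, each fibred over $T$ with two sections. The second section of $S_i$ and the first of $S_{i+1}$ have the same map to $F$. The first section of $S_1$ maps to $x$, and the second section of $S_k$ covers $\Gamma$. On each $S_i$, the divisor $L$ is nef and trivial on fibres. By the Hodge index theorem it is numerically a multiple of a fibre, so it has the same degree on both sections. Thus $L\cdot\Gamma=0$.
\end{proof}

\begin{lemma}\label{lem:datum}
For some positive multiple $L'$ of $L$, there is an isomorphism $\theta\colon p_1^*L'\to p_2^*L'$ on the reduced scheme $\cR$ with $\theta_{y,z}\theta_{x,y}=\theta_{x,z}$.
\end{lemma}

\begin{proof}
Let $\widetilde X=\mathbb P(\cO_X\oplus\cO_X(L))$, with nef tautological class $\zeta$. Let $\widetilde\Delta$ be the pullback of $\Delta$, and put $\widetilde L=2(\zeta+L)$. Then
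\[
\widetilde L-(K_{\widetilde X}+\widetilde\Delta)=4\zeta+(L-K_X-\Delta)
\]
is ample. So Lemma~\ref{lem:closed} applies to the fibre $\widetilde F$, and gives a closed relation $\widetilde\cR$, which is invariant under $\mathbb G_m$.

The two distinguished sections of $\widetilde F\to F$ have classes $\zeta$ and $\zeta-L$. Their complement $\mathbb L$ is the $\mathbb G_m$-torsor of $L$. Both classes vanish on $\widetilde L$-trivial curves, so $\mathbb L$ is a union of equivalence classes. If $\Gamma\subset F$ is an integral $L$-trivial curve, then $\widetilde L^2=0$ on the ruled surface over it. By Lemma~\ref{lem:closed}(2), every point of $\mathbb L|_\Gamma$ lies on an $\widetilde L$-trivial curve mapping onto $\Gamma$.

Therefore $\mathcal G=(\widetilde\cR\cap(\mathbb L\times\mathbb L))/\mathbb G_m$ is a closed subgroupoid of $\operatorname{Isom}(p_1^*L,p_2^*L)$, whose image in $F\times F$ is $\cR$. For a section $\sigma$ of $\mathbb L$ over an open set $F_0$, the part of $\mathcal G$ over $F_0\times F$ is $\{(x,\tilde y)\mid\sigma(x)\sim\tilde y\}$. This is closed in $F_0\times\widetilde F$ and contained in $F_0\times\mathbb L$. Hence $\mathcal G\to\cR$ is finite.

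Its fibres are thus cosets of finite subgroups of $\mathbb G_m$ of bounded order. After replacing $L$ by a multiple and $\mathcal G$ by its image, the map $\mathcal G\to\cR$ is finite and bijective. A power of the tautological isomorphism on $\mathcal G$ then descends to $\cR$, by Theorem~\ref{thm:inputs}(2).
\end{proof}

\begin{proposition}\label{prop:fibre}
The divisor $L|_F$ is semiample.
\end{proposition}

\begin{proof}
Replace $L$ by $L'$. Call a section of a multiple of $L$ on a reduced closed subset \emph{invariant} if $\theta$ matches its values at equivalent points. We replace sections by powers when necessary, so that Theorem~\ref{thm:inputs}(2) applies. We show by Noetherian induction that on each closed subset $T\subset F$ the invariant sections have no common zero. Classes and saturations are taken inside $T$. Saturations of closed sets are closed, by Lemma~\ref{lem:closed}(1).

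Suppose first that a proper closed subset $T'\subset T$ meets every class. For an invariant section $s$ on $T'$, the section $\theta(p_1^*s)$ on $\cR\cap(T'\times T)$ is constant on the fibres of the proper surjection $p_2$. So it descends to an invariant section on $T$. These sections have no common zero, by induction.

Otherwise, every proper closed subset has proper saturation. Fix an irreducible component $V$ of $T$. Let $T'$ be the saturation of the union of the other components and an ample divisor on $V$. The classes outside $T'$ are complete and lie in an affine variety, so they are finite. Enlarging the proper saturated closed set $T'$, we may assume that each of them has exactly $r$ points.

Let $\Sigma^\circ\subset T^r$ be the locally closed set of tuples enumerating such a class, and let $\Sigma$ be its closure. Then $p_1(\Sigma\setminus\Sigma^\circ)$ is not dense in $V$, and we enlarge $T'$ to contain it. Let $s$ be a section on $T$ whose restriction to $T'$ is invariant. Consider the section
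\[
(x_1,\dots,x_r)\longmapsto\prod_i\theta_{x_i,x_1}(s(x_i))
\]
on $\Sigma$, together with $s^r$ on $T'$. They are constant on the fibres of $\Sigma\sqcup T'\to T$. So they descend to an invariant section on $T$, which is nonzero on each class where $s$ has no zero. It remains to find such an $s$ for each class.

No point outside $T'$ lies on an $L$-trivial curve in $T$. By Lemma~\ref{lem:closed}(2), $T'$ contains every positive-dimensional subvariety of $T$ on which $L$ is not big. By induction and Theorem~\ref{thm:inputs}(1), $L|_T$ is semiample. Let $h\colon T\to Z$ be the associated morphism with connected fibres. Then $T'=h^{-1}(h(T'))$.

Every invariant section on $T'$ has a power which descends to $h(T')$ and extends to $Z$. By induction, this treats the classes in $T'$. For a class outside $T'$, pull back a section from $Z$ which vanishes on $h(T')$ and at no point of the finite image of the class.
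\end{proof}

\section{Proof of the cone and contraction theorems}

\begin{proof}[Proof of Theorem~\ref{thm:bpf}]
Proposition~\ref{prop:fibre} gives semiampleness on the fibres of positive characteristic. The scheme $U_\Q$ is empty or of finite type over a field of characteristic zero. So $L$ is semiample on $X_\Q$, by \cite[Theorem 13.1]{Fuj} over the algebraic closure of that field. Apply Theorem~\ref{thm:inputs}(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Take $H$ as in Lemma~\ref{lem:quadrics}. Replacing it by a multiple, we may assume that for every $\R$-Cartier divisor $D$ there is a Cartier divisor $P$ with both $P-D$ and $D+2H-P$ nef. Fix an ample $\Q$-divisor $A$, and choose $N$ with $NA-3H$ ample. Let $b$ be given by Theorem~\ref{thm:sep}. We may assume that $b\ge2N\dim X$.

Let $L$ be an $\R$-Cartier divisor which is nef but not ample, and such that $L-(K_X+\Delta+A)$ is ample. We claim that some geometric fibre contains an $L$-trivial curve of $H$-degree at most $b$. Since ampleness on fibres is an open condition, $L$ is not ample on some geometric fibre $F$.

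Suppose that $F$ has characteristic zero. Then \cite[Theorem 1.1]{Fuj} gives an $L$-trivial curve $\Gamma$ with $A\cdot\Gamma\le-(K_X+\Delta)\cdot\Gamma\le2\dim X$, which proves the claim.

Suppose that $F$ has positive characteristic, and that the claim fails. Curves of $H$-degree at most $b$ have finitely many classes, so for $m\gg0$ every curve has $(H+mL)$-degree greater than $b$. Choose $P$ as above for $D=mL$, and put $M=H+P$ and $G=(m+N)L$. Then $G-M-N(K_X+\Delta)$ is ample, and no curve has $M$-degree at most $b$. By Theorem~\ref{thm:sep}(2), the Seshadri constant of $G|_F$ is at least $1$ at every point. Hence $G^{\dim V}\cdot V\ge1$ for every subvariety $V\subset F$. The Nakai--Moishezon criterion for $\R$-divisors \cite{CP,FM} makes $G|_F$ ample, a contradiction. This proves the claim.

Let $\mathcal C$ be the closed cone generated by $\NE(X/U)_{K_X+\Delta+A\ge0}$ and the finitely many classes of curves of $H$-degree at most $b$. Suppose that $\mathcal C\neq\NE(X/U)$. Choose a class which is positive on $\mathcal C\setminus0$ and not nef, and add the least multiple of $H$ which makes it nef. A large multiple $L$ of the result satisfies the hypotheses of the claim, by Kleiman's criterion, and is positive on $\mathcal C\setminus0$. This is a contradiction, so $\mathcal C=\NE(X/U)$.

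Thus only finitely many extremal rays are $(K_X+\Delta+A)$-negative, and each is spanned by a curve. Letting $A$ tend to zero gives countability and (2). Assertion (1) holds because a closed cone containing no line is the sum of its extremal rays.

By what we have shown, $\NE(X/U)$ is rational polyhedral near $R_i$. So there is a nef Cartier divisor $L$ vanishing on $\NE(X/U)$ exactly along $R_i$. After replacing $L$ by a multiple, $L-(K_X+\Delta)$ is ample. By Theorem~\ref{thm:bpf}, $L$ is semiample, and the associated contraction proves (3). For (4), apply Theorem~\ref{thm:bpf} to $D$ over $Z$. It shows that $D$ is semiample over $Z$, and $D$ is also numerically trivial over $Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rat}]
At the threshold $t>0$, the nef divisor $H+t(K_X+\Delta)$ vanishes on an extremal ray. This ray is $(K_X+\Delta)$-negative, so it is spanned by a curve $\Gamma$. Then $t=-H\cdot\Gamma/\bigl((K_X+\Delta)\cdot\Gamma\bigr)$ is rational.
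\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:length}]
Let $f\colon X\to Z$ be the contraction of $R_i$. Suppose that it is not birational, and let $F$ be the normalization of the reduced geometric generic fibre. By \cite[Theorem 1.1]{Tan}, $(K_X+\Delta)|_F-K_F$ is $\Q$-linearly equivalent to an effective divisor. Apply bend-and-break \cite[Theorem 1.1]{JLR} to a general complete intersection curve in $F$ and the ample divisor $-(K_X+\Delta)|_F$. We obtain a rational curve of degree at most $\dim F+1$. Any component of a specialization to a closed point of $Z$ is a curve as required.

If $f$ is birational, then $K_X+\Delta$ is numerically equivalent over $Z$ to an effective $\Q$-divisor. In the fourfold case, \cite[Theorem 1.1(3)]{Wal} with base $Z$ gives the required curve.
\end{proof}

\end{document}
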